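\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{\partial\bar\partial}

\begin{document}

\title[Bottom of the spectrum and CR Yamabe invariant]{The bottom of the spectrum of K\"ahler--Einstein manifolds with nonnegative CR Yamabe invariant at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of S.-Y. Li and X. Wang, which is the complex counterpart of a theorem of J. M. Lee. If the boundary of a strictly pseudoconvex domain of complex dimension $n\geq2$ has nonnegative CR Yamabe invariant, then the spectrum of its complete K\"ahler--Einstein metric begins at $n^2$, as in complex hyperbolic space. More precisely, the invariant is nonnegative if and only if an inequality of Saint-Venant type holds in the interior. The proof applies a K\"ahler form of the Jerison--Lee identity to the minimizers of a free boundary problem.
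\end{abstract}

\maketitle

\begin{center}
\noindent{\it Key Words:} Cheng--Yau metric, bottom of the spectrum, CR Yamabe invariant, Jerison--Lee identity, one-phase free boundary problem.

\medskip
\noindent{\bf AMS subject classification:} 32Q20, 32V20, 58J50, 35R35
\end{center}

\section{Introduction}

The \emph{bottom of the spectrum} of a complete Riemannian manifold $(M,g)$ is the number
$$
\lambda_0(M)=\inf_{0\not\equiv\psi\in C_c^\infty(M)}\frac{\int_M|\nabla\psi|^2}{\int_M\psi^2}\,.
$$
On complex hyperbolic space $\mathbb{CH}^n$, normalized by $\Ric=-2(n+1)g$, it equals $n^2$. Munteanu \cite{Mu} proved that this is the largest possible value for complete K\"ahler manifolds of complex dimension $n$ with
\begin{equation}\label{ric}
\Ric\geq-2(n+1)g\,.
\end{equation}

By a \emph{strictly pseudoconvex domain} we mean a relatively compact domain $M$, with smooth strictly pseudoconvex boundary, in a complex manifold of dimension $n\geq2$. Cheng and Yau \cite{CY} showed that every such domain in $\mathbb C^n$ carries a unique complete K\"ahler metric with $\Ric=-2(n+1)g$. The same is true in a general complex manifold when the canonical bundle of $M$ is positive \cite{vC}. The boundary has a CR structure, whose \emph{CR Yamabe invariant} \cite{JL1} is
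$$
Y(\partial M)=\inf_\theta\frac{\int_{\partial M}R_\theta\,\theta\wedge(d\theta)^{n-1}}{\big(\int_{\partial M}\theta\wedge(d\theta)^{n-1}\big)^{\frac{n-1}{n}}}\,.
$$
Here $\theta$ ranges over the contact forms with positive Levi form, and $R_\theta$ is the Tanaka--Webster scalar curvature. It is natural to ask how $\lambda_0(M)$ is related to the CR geometry of $\partial M$.

The Riemannian version of this question has a well-known answer. Lee \cite{Lee} proved that a conformally compact Einstein manifold has the same $\lambda_0$ as real hyperbolic space whenever its conformal infinity has nonnegative Yamabe invariant (see \cite{W1} for another proof). Li and Wang \cite{LW} proposed the following analogue.

\medskip
\noindent{\bf Conjecture:} {\em let $M$ be a strictly pseudoconvex domain with a complete K\"ahler metric satisfying $\Ric=-2(n+1)g$. If $Y(\partial M)\geq0$, then $\lambda_0(M)=n^2$.}
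\medskip

Partial results were obtained by Li and Tran \cite{LT}, Li and Wang \cite{LW} and Li \cite{Li}. They impose a sign condition on the defining function given by the K\"ahler potential, or on the curvature of the particular contact form which that function induces. To our knowledge the conjecture has remained open in every dimension. The difficulty is that Lee's maximum principle argument breaks down for a general contact form (see Remark \ref{r-max}).

Our first result proves the conjecture.

\begin{theorem}\label{t1}
Let $M$ be a strictly pseudoconvex domain of complex dimension $n\geq2$, and let $g$ be a complete K\"ahler metric on $M$ with $\Ric=-2(n+1)g$. If $Y(\partial M)\geq0$, then $\lambda_0(M)=n^2$.
\end{theorem}

The Einstein equation is needed only asymptotically, and a stronger inequality characterizes the sign of $Y(\partial M)$. Let $\rho>0$ be a smooth defining function of $M$, and let $g_F$ be Fefferman's approximately Einstein metric near $\partial M$ (see Section \ref{prel}). We call a K\"ahler metric $g$ on $M$ \emph{asymptotically Einstein} if
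\begin{equation}\label{ae}
|g-g_F|_{g_F}=O(\rho^{1+\delta})\quad\text{for some }\delta>0\,.
\end{equation}

\begin{theorem}\label{t2}
Let $g$ be an asymptotically Einstein K\"ahler metric satisfying \eqref{ric} on a strictly pseudoconvex domain $M$ of complex dimension $n\geq2$. Then $Y(\partial M)\geq0$ if and only if
\begin{equation}\label{SV}
4n\int_Mv\leq\int_{\{v>0\}}\big(|\nabla v|^2+1\big)
\end{equation}
for every Lipschitz function $v\geq0$ with compact support. In this case $\lambda_0(M)=n^2$.
\end{theorem}

\begin{remark}
{\rm Some hypothesis on the boundary is necessary in Theorem \ref{t1}. Let $n\geq3$ and $M=\mathbb{CH}^n/\Gamma$, where $\Gamma$ is a torsion-free cocompact lattice in $SU(n-1,1)$. If $d$ is the distance to $\mathbb{CH}^{n-1}/\Gamma$, then $(\cosh d)^{2-2n}$ is an $L^2$ eigenfunction with eigenvalue $4(n-1)<n^2$.}
\end{remark}

The main implication in Theorem \ref{t2} comes from a statement which involves no structure at infinity. Given a relatively compact open set $\Omega$ with smooth boundary and no compact component, we write $|\Omega|$ for its volume. We define its \emph{torsion function} $v_\Omega$ and the number $\Lambda_\Omega$ by
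\begin{equation}\label{tors}
\Delta v_\Omega=-2n\ \text{ in }\Omega\,,\qquad v_\Omega=0\ \text{ on }\partial\Omega\,,\qquad
\Lambda_\Omega=\max\Big\{1,\ \max_{\partial\Omega}|\nabla v_\Omega|^2\Big\}\,.
\end{equation}

\begin{theorem}\label{t3}
Let $(M,g)$ be a complete connected K\"ahler manifold of complex dimension $n$ satisfying \eqref{ric} and $\lambda_0(M)>0$. Suppose that $M$ has an exhaustion by smooth relatively compact open sets $\Omega_j$ such that
$$
|\Omega_j|\,(\Lambda_{\Omega_j}-1)^n\longrightarrow0\,.
$$
Then \eqref{SV} holds and $\lambda_0(M)\geq n^2$.
\end{theorem}

The same argument gives an estimate on a single domain.

\begin{corollary}\label{cor}
Let $\Omega$ be a relatively compact domain with smooth nonempty boundary in a K\"ahler manifold of complex dimension $n$ satisfying \eqref{ric}. If $|\nabla v_\Omega|\leq1$ on $\partial\Omega$, then the first Dirichlet eigenvalue of $\Omega$ is at least $n^2$.
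\end{corollary}

Our starting point is the work of Catino, Monticelli, Roncoroni and Wang \cite{CMRW} on the CR Yamabe equation on Sasakian manifolds. They use the fact that, in the curved form of the Jerison--Lee identity \cite{JL}, a Ricci lower bound contributes one more nonnegative term, so that the identity can be integrated to obtain global information on a noncompact space. We carry this idea over to the K\"ahler interior, where the two Jerison--Lee tensors give a vector field with nonnegative divergence for the torsion equation. The part of our identity involving the Hermitian tensor underlies Wang's integral formula \cite{W2}, and Munteanu's upper bound \cite{Mu} also rests on treating the two parts of the Hessian separately.

We apply the identity to the minimizers of a one-phase functional of Alt--Caffarelli type \cite{AC}, which plays the role of the brane action of Witten and Yau \cite{WY} in the real case. This gives a differential inequality for the minimum value, in the spirit of the one of Bavard and Pansu \cite{BP} for the isoperimetric profile. If \eqref{SV} fails, the inequality forces the volumes of the minimizers to grow at a rate which is possible only when $Y(\partial M)<0$. No regularity of the free boundary is used.

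\medskip
\noindent{\bf Organization of the paper.} Section \ref{prel} contains the differential identity, the resulting inequality on level sets, and the barriers at infinity. In Section \ref{int} we estimate the minimizers of the free boundary problem. The results above are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prel}

\subsection{Notations.}
We denote the complex structure by $J$, identify symmetric $2$-tensors with endomorphisms, and put $t_+=\max\{t,0\}$. In holomorphic coordinates our normalization is
$$
\Delta f=4g^{j\bar k}f_{j\bar k}\,,\qquad|\nabla f|^2=4g^{j\bar k}f_jf_{\bar k}\,,
$$
so that $\mathbb{CH}^n$ is the unit ball with $g_{j\bar k}=-\partial_j\partial_{\bar k}\log(1-|z|^2)$.

Let $M$ be a strictly pseudoconvex domain. By \cite{F}, each holomorphic chart $z$ around a boundary point carries a smooth local defining function $\rho_z$, positive in $M$, such that
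\begin{equation}\label{fef}
\rho_z^{\,n+1}\det\big(-\partial_j\partial_{\bar k}\log\rho_z\big)=1+O(\rho_z^{\,n+1})\,.
\end{equation}
This function is unique modulo $O(\rho_z^{\,n+2})$. Using a partition of unity, we may therefore arrange that $\rho_w=|\det(\partial w/\partial z)|^{2/(n+1)}\rho_z$ on overlaps. Then
$$
(g_F)_{j\bar k}=-\partial_j\partial_{\bar k}\log\rho_z
$$
is a well-defined K\"ahler metric near $\partial M$. We need the following weak form of the boundary estimates of Cheng and Yau \cite{CY}. See \cite{vC} for domains in complex manifolds, and \cite{LM} for the full expansion.

\begin{theorem}\label{t-CY}
A complete K\"ahler metric with $\Ric=-2(n+1)g$ on a strictly pseudoconvex domain is unique and satisfies \eqref{ae}.
\end{theorem}

Put $\varphi=-\rho_z$. Following \cite{GL}, let $Z_1,\dots,Z_{n-1}$ be a local frame of $\ker\partial\varphi\subset T^{1,0}$ which is orthonormal for $\ddb\varphi$. Let $\xi$ be the $(1,0)$ vector field with $\partial\varphi(\xi)=1$ and $\ddb\varphi(\xi,\bar Z_\alpha)=0$ for all $\alpha$, and set $r=\ddb\varphi(\xi,\bar\xi)$. These objects are smooth up to the boundary. Since
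$(g_F)_{j\bar k}=\rho_z^{-1}\varphi_{j\bar k}+\rho_z^{-2}\varphi_j\varphi_{\bar k}$, the inverse metric is
\begin{equation}\label{inv}
\big(g_F^{j\bar k}\big)=\rho_z\sum_\alpha Z_\alpha\otimes\bar Z_\alpha+\frac{\rho_z^2}{1+r\rho_z}\,\xi\otimes\bar\xi\,.
\end{equation}

On $\partial M$ the contact form $\theta_z=i\bar\partial\varphi$ has Reeb field $i(\xi-\bar\xi)$. If $f$ is smooth up to the boundary and $f_{\alpha\bar\alpha}$ denotes its Tanaka--Webster derivatives with respect to $\theta_z$, then \cite{GL}
\begin{equation}\label{tw}
\sum_\alpha\ddb f(Z_\alpha,\bar Z_\alpha)=\sum_\alpha f_{\alpha\bar\alpha}+(n-1)\,\xi f\quad\text{on }\partial M\,.
\end{equation}
Because of \eqref{fef}, the formula of Li and Luk \cite{LL} for the Webster curvature reduces to $R_{\theta_z}=n(n-1)r$. The transformation law in \cite{Lee0} then gives, for $\theta=e^f\theta_z$,
\begin{equation}\label{conf}
\frac{e^fR_\theta}{n(n-1)}=r-\frac{2}{n-1}\,\mathrm{Re}\sum_\alpha f_{\alpha\bar\alpha}-\sum_\alpha|Z_\alpha f|^2\,.
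\end{equation}

Finally, $\partial M$ is connected \cite{KR}. The first eigenfunction of the CR Yamabe operator \cite{JL1} thus provides a smooth contact form with $R_\theta\geq0$ if $Y(\partial M)\geq0$, and one with $R_\theta<0$ if $Y(\partial M)<0$.

\subsection{A differential identity and an inequality on level sets}
Let $u$ be a smooth solution of $\Delta u=2n$ on an open subset of a K\"ahler manifold of complex dimension $n$, and put $X=\nabla u$. We define symmetric endomorphisms $S$, $E$, $D$ by
\begin{equation}\label{tens}
\nabla X=\mathrm{Id}-X\otimes X+JX\otimes JX+S\,,\qquad E=\tfrac12(S-JSJ)\,,\qquad D=\tfrac12(S+JSJ)\,.
\end{equation}
All three are trace free, $E$ commutes with $J$, and $D$ anticommutes with $J$. In complex notation $E$ is the trace-free part of $u_{j\bar k}$ and $D$ is $u_{jk}+2u_ju_k$. Up to sign, these are the Jerison--Lee tensors of the function $-u$. They vanish for $u=\log\cosh d(o,\cdot)$ on $\mathbb{CH}^n$.

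\begin{proposition}\label{p-JL}
The vector field $W=e^{2u}DX+(2-e^{2u})EX$ satisfies
$$
\dv W=e^{2u}|D|^2+(2-e^{2u})|E|^2+e^{2u}\big(\Ric(X,X)+2(n+1)|X|^2\big)\,.
$$
\end{proposition}

\begin{proof}
The tensor $X\otimes X-JX\otimes JX$ anticommutes with $J$, so $\mathrm{Id}+E$ is the Hermitian part of $\nabla^2u$. On a K\"ahler manifold $u_{j\bar kl}$ is symmetric in $j$ and $l$. Hence this Hermitian part has divergence $\frac12\nabla\Delta u=0$, that is, $\dv E=0$.

Next, $\dv\nabla^2u=\Ric(X)$ and $\dv(JX)=0$. By \eqref{tens},
$$
\nabla_XX=(1-|X|^2)X+SX\,,\qquad\nabla_{JX}(JX)=-(1+|X|^2)X+JSJX\,.
$$
It follows that
$$
\dv D=\dv S=\Ric(X)+2nX+\nabla_XX-\nabla_{JX}(JX)=\Ric(X)+2(n+1)X+2EX\,.
$$
We also have $\langle E,\nabla X\rangle=|E|^2$ and $\langle D,\nabla X\rangle=|D|^2-2D(X,X)$. Therefore
\begin{align*}
\dv(EX)&=|E|^2\,,\\
\dv(DX)&=|D|^2+2E(X,X)-2D(X,X)+\Ric(X,X)+2(n+1)|X|^2\,.
\end{align*}
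The derivatives of the two weights in $W$ contribute $2e^{2u}\big(D(X,X)-E(X,X)\big)$, which cancels the terms linear in $D$ and $E$.
\end{proof}

\begin{remark}\label{r-max}
{\rm The function $P=e^{2u}(|X|^2-1)$ is the analogue of the one used by Lee. It has gradient $2e^{2u}SX$, and in the Einstein case the formulas above give
$$
\Delta P=2e^{2u}\big(|S|^2+4E(X,X)\big)\,.
$$
So $P$ is subharmonic when $E=0$, that is, when $u$ is a K\"ahler potential. In general the last term has no sign.}
\end{remark}

\begin{lemma}\label{l-level}
Assume \eqref{ric}. Let $v\geq0$ be a continuous function with compact support which is smooth and satisfies $\Delta v=-2n$ in $\{v>0\}$. Put $X=-\nabla v$ and, for $c>0$,
$$
V(c)=|\{v>c\}|\,,\qquad I(c)=\int_{\{v>c\}}\dv\big(|X|^2X\big)\,.
$$
Then, for almost every $c>0$,
\begin{equation}\label{flux}
\int_{\{v=c\}}|\nabla v|=2nV(c)\,,\qquad\int_{\{v=c\}}|\nabla v|^3=I(c)\,,
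\end{equation}
and for all $0<a<c$,
\begin{equation}\label{ode}
I(c)\leq I(a)+\int_a^c\big(2I(s)-4n(n+1)V(s)\big)\,ds\,.
\end{equation}
\end{lemma}

\begin{proof}
By Sard's theorem almost every $s>0$ is a regular value of $v$. For such $s$ the set $\{v\geq s\}$ is compact, with smooth boundary and outer normal $X/|X|$. The divergence theorem gives \eqref{flux}.

On this set we apply Proposition \ref{p-JL} to $u=s-v\leq0$. We have $\dv W\geq0$ inside and $W=SX$ on the boundary, so
\begin{equation}\label{Spos}
\int_{\{v=s\}}\frac{S(X,X)}{|X|}\geq0\,.
\end{equation}
By \eqref{tens},
$$
\dv\big(|X|^2X\big)=2(n+1)|X|^2-2|X|^4+2S(X,X)\,.
$$
This expression vanishes at the critical points of $v$, so we may integrate it over $\{a<v\leq c\}$ with the coarea formula. Then \eqref{flux} and \eqref{Spos} give \eqref{ode}.
\end{proof}

\subsection{Comparison functions at infinity}
In this subsection $g$ is an asymptotically Einstein K\"ahler metric on a strictly pseudoconvex domain $M$. We may take $\delta\leq\frac12$ in \eqref{ae}, and we put $\gamma=2+2\delta\in(2,3]$.

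\begin{lemma}\label{l-b}
For every contact form $\theta$ with positive Levi form there is a smooth defining function $\rho$ of $M$ such that $b=-\frac12\log\rho$ satisfies
\begin{equation}\label{bexp}
\Delta b=2n+O(e^{-\gamma b})\,,\qquad|\nabla b|^2=1-\frac{R_\theta}{n(n-1)}\,e^{-2b}+O(e^{-\gamma b})\,,
\end{equation}
where $R_\theta$ is extended smoothly to $\overline M$. For large $c$, the volume of $\{b<c\}$ and the area of $\{b=c\}$ are comparable to $e^{2nc}$.
\end{lemma}

\begin{proof}
Choose $\rho$ with $\theta=-i\bar\partial\rho$ on $\partial M$. Locally $\rho=e^f\rho_z$ and $\theta=e^f\theta_z$, and the form $\ddb f$ does not depend on the chart. Replacing $\rho$ by $\rho e^{h\rho}$ leaves $\theta$ unchanged, and adds $-(n-1)h$ to the trace of $\ddb f$ with respect to the Levi form of $\theta$. We choose $h$ so that this trace vanishes on $\partial M$.

Since $b=-\frac12\log\rho_z-\frac12f$, formula \eqref{inv} gives
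$$
\Delta_{g_F}b=2n-\tfrac12\Delta_{g_F}f=2n+O(\rho^2)
$$
and
\begin{align*}
|\nabla b|^2_{g_F}&=\frac{|1-\rho_z\,\xi f|^2}{1+r\rho_z}+\rho_z\sum_\alpha|Z_\alpha f|^2\\
&=1-\rho_z\Big(r+2\,\mathrm{Re}\,\xi f-\sum_\alpha|Z_\alpha f|^2\Big)+O(\rho^2)\,.
\end{align*}
The left-hand side of \eqref{tw} is zero by our choice of $h$. Thus, by \eqref{conf}, the last bracket equals $e^fR_\theta/(n(n-1))$ on $\partial M$. This proves \eqref{bexp} for $g_F$.

The forms $\partial b$ and $\ddb b$ are bounded with respect to $g_F$, and the Laplacian of a K\"ahler metric involves no derivatives of the metric. So \eqref{ae} gives \eqref{bexp} for $g$. The last assertion holds because the volume form of $g$ is comparable to $\rho^{-n-1}$ times a smooth volume form on $\overline M$, and $|\nabla b|\to1$.
\end{proof}

\begin{lemma}\label{l-barrier}
We have $0<\lambda_0(M)\leq n^2$. If $R_\theta\geq0$, then the sets $\Omega_c=\{b<c\}$ satisfy $\Lambda_{\Omega_c}\leq1+Ce^{-\gamma c}$ for all large $c$.
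\end{lemma}

\begin{proof}
For $s>n$ the function $e^{-sb}$ belongs to $H^1(M)$, and its $L^2$ norm tends to infinity as $s\downarrow n$. Since $|\nabla b|\to1$ at infinity, its Rayleigh quotient tends to $n^2$. Hence $\lambda_0(M)\leq n^2$.

Since $\gamma(2n-\gamma)\geq3$, there is $c_0$ such that on $\{b\geq c_0\}$ we have $|\nabla b|\geq\frac12$ and
$$
\Delta e^{-\gamma b}=\gamma\big(\gamma|\nabla b|^2-\Delta b\big)e^{-\gamma b}\leq-e^{-\gamma b}\,.
$$
Define
$$
G=e^{-\gamma b}\ \text{ on }\{b\geq c_0\}\,,\qquad G=e^{-\gamma c_0}+\eps\,v_{\Omega_{c_0}}\ \text{ on }\Omega_{c_0}\,.
$$
For small $\eps>0$ the outer normal derivative of $G$ jumps downwards across $\partial\Omega_{c_0}$. So, for some $\kappa>0$, we have $G\geq\kappa e^{-\gamma b}$ and $\Delta G\leq-\kappa G$ weakly on $M$. Testing the last inequality with $\psi^2/G$ gives $\lambda_0(M)\geq\kappa$.

By \eqref{bexp} we can fix $A>0$, independent of $c>c_0$, such that
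$$
h=c-b+A(G-e^{-\gamma c})
$$
satisfies $\Delta h\leq-2n$ weakly. As $h=0$ on $\partial\Omega_c$, we get $0\leq v_{\Omega_c}\leq h$. If $R_\theta\geq0$, it follows that on $\partial\Omega_c$
\[
|\nabla v_{\Omega_c}|\leq|\nabla h|=(1+A\gamma e^{-\gamma c})|\nabla b|\leq1+Ce^{-\gamma c}\,.\qedhere
\]
\end{proof}

\section{Integral estimates}\label{int}

Throughout this section $\Omega$ is a fixed set as in \eqref{tors}, in a K\"ahler manifold satisfying \eqref{ric}. For $\Lambda\geq1$ and $0\leq v\in H^1_0(\Omega)$, extended by zero outside $\Omega$, we define
$$
\En_\Lambda(v)=\int_\Omega\big(|\nabla v|^2-4nv\big)+\Lambda\,|\{v>0\}|\,,\qquad m(\Lambda)=\min_{0\leq v\in H_0^1(\Omega)}\En_\Lambda(v)\,.
$$
The minimum is attained, by the Poincar\'e inequality and lower semicontinuity. Note that \eqref{SV} is the inequality $\En_1\geq0$. Unspecified constants in this section may depend on $\Omega$, $\Lambda$ and the minimizer; none of them appears in Proposition \ref{p-mono}.

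We need one property of minimizers. In Euclidean space, without the linear term, it is due to Alt and Caffarelli \cite{AC}. We adapt the standard argument so as to cover the points of $\partial\Omega$ as well.

\begin{lemma}\label{l-grad}
Let $\Lambda>\Lambda_\Omega$ and let $v$ minimize $\En_\Lambda$. Then $v$ is Lipschitz, $\Delta v=-2n$ in $\{v>0\}$, and
$$
\sup_{\{0<v<c\}}|\nabla v|^2\leq\Lambda+o(1)\quad\text{as }c\downarrow0\,.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: continuity.} Replacing $v$ by $\min\{v,v_\Omega\}$ lowers $\En_\Lambda$ by $\int|\nabla(v-v_\Omega)_+|^2$. Hence $v\leq v_\Omega$.

Let $B\subset\Omega$ be a small ball, and let $h$ solve $\Delta h=-2n$ in $B$ with $h=v$ on $\partial B$. Minimality gives $\int_B|\nabla(v-h)|^2\leq\Lambda|B|$. By Morrey's iteration $v$ is locally H\"older continuous, and it is continuous across $\partial\Omega$ because $v\leq v_\Omega$. Variations supported in the open set $\{v>0\}$ give $\Delta v=-2n$ there.

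\smallskip
\emph{Step 2: comparison.} Let $O\subset\Omega$ be a smooth open set, and let $\psi\in C^2(\overline O)$ satisfy
$$
\Delta\psi\geq0\ \text{ and }\ |\nabla\psi|^2>\Lambda\ \text{ in }O\,,\qquad\psi\leq v\ \text{ on }\partial O\,.
$$
We claim that $\psi\leq v$ in $O$. Put $\zeta=(\psi-v)_+\in H^1_0(O)$ and $N=\{\zeta>0,\ v=0\}$. Then
$$
0\leq\En_\Lambda(v+\zeta)-\En_\Lambda(v)=\int_O\big(2\langle\nabla\psi,\nabla\zeta\rangle-4n\zeta-|\nabla\zeta|^2\big)+\Lambda|N|\leq\Lambda|N|-\int_O|\nabla\zeta|^2\,.
$$
Almost everywhere on $N$ we have $|\nabla\zeta|^2=|\nabla\psi|^2>\Lambda$. So $|N|=0$, and then $\zeta=0$.

\smallskip
\emph{Step 3: Lipschitz bound.} Let $v(x)>0$, and let $d=d(x)$ be the distance from $x$ to $\{v=0\}$. We claim that $v(x)\leq Cd$ when $d$ is small. If $B(x,2d)\not\subset\Omega$, this follows from $v\leq v_\Omega$.

Otherwise, the Harnack inequality gives $v\geq\mu:=c_1v(x)-Cd^2$ on $B(x,d/2)$, and we may assume $\mu>0$. On the annulus $\{d/2<t<2d\}$, where $t$ is the distance to $x$, consider
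$$
\psi=\mu\,\frac{(t/d)^{-2n}-2^{-2n}}{2^{2n}-2^{-2n}}\,.
$$
For small $d$ this function is subharmonic and $|\nabla\psi|\geq c_2\mu/d$. It is at most $v$ on the boundary of the annulus and positive inside, where $v$ has a zero. Step 2 therefore forces $c_2\mu/d\leq\sqrt\Lambda$, which proves the claim. Interior gradient estimates now show that $v$ is Lipschitz.

\smallskip
\emph{Step 4: the sharp bound.} Let $\ell$ be the upper limit of $|\nabla v(x)|$ as $d(x)\to0$ with $v(x)>0$. By compactness it suffices to show that $\ell^2\leq\Lambda$. Suppose that $\ell^2>\Lambda$.

Take points $x_j$ with $d_j=d(x_j)\to0$ and $|\nabla v(x_j)|\to\ell$, and zeros $y_j$ of $v$ at distance $d_j$ from $x_j$. Along a subsequence, the functions $v_j(x)=d_j^{-1}v(\exp_{y_j}(d_jx))$ converge locally uniformly on $\mathbb R^{2n}$ to an $\ell$-Lipschitz function $v_\infty\geq0$ with $v_\infty(0)=0$. This function is harmonic in $\{v_\infty>0\}$. It is also harmonic in a ball $B(e,1)$ with $|e|=1$ and $|\nabla v_\infty(e)|=\ell$, and so it is positive in that ball.

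Rotate the coordinates so that $\partial_1v_\infty(e)=\ell$. By the strong maximum principle, $\partial_1v_\infty\equiv\ell$ on the component of $\{v_\infty>0\}$ containing $B(e,1)$. Hence $v_\infty=\ell x_1$ there. Since $v_\infty$ vanishes on the boundary of this component, the component is the half-space $\{x_1>0\}$. Thus
\begin{equation}\label{half}
v_\infty\geq\ell\,(x_1)_+\quad\text{in }\mathbb R^{2n}\,.
\end{equation}

If $\mathrm{dist}(y_j,\partial\Omega)/d_j\to0$, then $v\leq v_\Omega$ gives $v_\infty(x)\leq\sqrt{\Lambda_\Omega}\,|x|$, contradicting \eqref{half}. So, along a subsequence, the rescaled copies of $\Omega$ contain a fixed ball around the origin. As \eqref{half} is invariant under dilations, we may assume that this is the unit ball $B$. Fix $\ell'\in(\sqrt\Lambda,\ell)$ and put
$$
\psi(x)=\ell'\Big(x_1+\eps\big(4nx_1^2-|x|^2+\tfrac12\big)\Big)\,.
$$
For small $\eps>0$ we have $\Delta\psi>0$ and $|\nabla\psi|^2>\Lambda$ on $\overline B$, and $\psi<\ell\,(x_1)_+$ on $\partial B$. For large $j$ the first two inequalities hold for the rescaled metrics, and $\psi<v_j$ on $\partial B$. Step 2 then yields $0=v_j(0)\geq\psi(0)>0$, a contradiction.
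\end{proof}

The differential identity enters through the next estimate, which bounds the cost of lowering a minimizer by a constant.

\begin{lemma}\label{l-second}
Let $\Lambda>\Lambda_\Omega$, let $v\not\equiv0$ minimize $\En_\Lambda$, and put $V_0=|\{v>0\}|$. Then, as $c\downarrow0$,
\begin{align}
|\{v>c\}|&=V_0\Big(1-\frac{2n}{\Lambda}\,c\Big)+O(c^2)\,,\label{Vexp}\\
\En_\Lambda\big((v-c)_+\big)&\leq m(\Lambda)+2nV_0\Big(1-\frac1\Lambda\Big)c^2+O(c^3)\,.\label{Eexp}
\end{align}
\end{lemma}

\begin{proof}
Let $V$ and $I$ be as in Lemma \ref{l-level}. By \eqref{flux} and the coarea formula, $\int_{\{v\leq c\}}|\nabla v|^2=2n\int_0^cV$. Also $\int\min\{v,c\}=\int_0^cV$. Therefore
\begin{equation}\label{diff}
\En_\Lambda\big((v-c)_+\big)-m(\Lambda)=2n\int_0^cV(s)\,ds-\Lambda\big(V_0-V(c)\big)\,.
\end{equation}
The left-hand side is nonnegative and $V\leq V_0$, so
\begin{equation}\label{Vlow}
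V(c)\geq V_0\Big(1-\frac{2n}{\Lambda}\,c\Big)\,.
\end{equation}

By \eqref{flux} and Lemma \ref{l-grad}, the function $I$ is essentially bounded, and $I(a)\leq2n\Lambda V_0+o(1)$ as $a\downarrow0$ through regular values. Letting $a\downarrow0$ in \eqref{ode}, we first obtain $I(c)\leq2n\Lambda V_0+O(c)$. Inserting this bound and \eqref{Vlow} into \eqref{ode} gives
$$
I(c)\leq2n\Lambda V_0\Big(1+2\Big(1-\frac{n+1}{\Lambda}\Big)c+O(c^2)\Big)\,.
$$
Now the coarea formula, the Cauchy--Schwarz inequality, \eqref{flux} and \eqref{Vlow} yield
\begin{align}
V_0-V(c)&\geq\int_0^c\int_{\{v=s\}}\frac1{|\nabla v|}\,ds\geq\int_0^c\frac{4n^2V(s)^2}{I(s)}\,ds\notag\\
&\geq\frac{2nV_0}{\Lambda}\int_0^c\Big(1-\frac{4n}{\Lambda}\,s-2\Big(1-\frac{n+1}{\Lambda}\Big)s-Cs^2\Big)ds\notag\\
&\geq\frac{2nV_0}{\Lambda}\Big(c-\Big(1+\frac{n-1}{\Lambda}\Big)c^2-Cc^3\Big)\,.\label{Vup}
\end{align}
Together with \eqref{Vlow}, this proves \eqref{Vexp}. By \eqref{Vexp} and \eqref{Vup}, the right-hand side of \eqref{diff} is at most
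$$
2nV_0\Big(c-\frac n\Lambda\,c^2\Big)-2nV_0\Big(c-\Big(1+\frac{n-1}{\Lambda}\Big)c^2\Big)+O(c^3)\,,
$$
which is \eqref{Eexp}.
\end{proof}

\begin{proposition}\label{p-mono}
For almost every $\Lambda>\Lambda_\Omega$, every minimizer $v$ of $\En_\Lambda$ satisfies
$$
\Big(1-\frac1\Lambda\Big)^n|\{v>0\}|\leq\Big(1-\frac1{\Lambda_\Omega}\Big)^n|\Omega|\,.
$$
\end{proposition}

\begin{proof}
The function $m$ is a minimum of affine functions of $\Lambda$, so it is concave. At a point of differentiability, $m'(\Lambda)=|\{v>0\}|\in[0,|\Omega|]$ for every minimizer $v$.

Let $\Lambda>\Lambda_\Omega$ be a point at which $m$ has a second order Taylor expansion. Almost every point has this property. We claim that
\begin{equation}\label{m2}
m''(\Lambda)\leq-\frac{n}{\Lambda(\Lambda-1)}\,m'(\Lambda)\,.
\end{equation}
If $m'(\Lambda)=0$, this follows from concavity. Otherwise let $v$ be a minimizer, so that $V_0=m'(\Lambda)>0$. For small $\tau>0$ put $c=\frac{\tau}{2(\Lambda-1)}$. By Lemma \ref{l-second},
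\begin{align*}
m(\Lambda+\tau)&\leq\En_\Lambda\big((v-c)_+\big)+\tau\,|\{v>c\}|\\
&\leq m(\Lambda)+\tau V_0+\frac{2nV_0}{\Lambda}\big((\Lambda-1)c^2-\tau c\big)+O(\tau^3)\\
&=m(\Lambda)+\tau V_0-\frac{nV_0}{2\Lambda(\Lambda-1)}\,\tau^2+O(\tau^3)\,,
\end{align*}
which proves \eqref{m2}.

By concavity the singular part of the measure $m''$ is nonpositive, so \eqref{m2} holds in the sense of distributions on $(\Lambda_\Omega,\infty)$. This means that $(1-1/\Lambda)^nm'(\Lambda)$ is nonincreasing. Since $m'\leq|\Omega|$, its limit as $\Lambda\downarrow\Lambda_\Omega$ is at most $(1-1/\Lambda_\Omega)^n|\Omega|$.
\end{proof}

\section{Proof of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{t3}}
Write $\lambda_0=\lambda_0(M)>0$. The hypothesis implies $\Lambda_{\Omega_j}\to1$. Fix $\Lambda>1$ outside the countably many null sets which Proposition \ref{p-mono} associates with the $\Omega_j$, and let $v_j$ minimize $\En_\Lambda$ in $\Omega_j$. For large $j$,
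$$
|\{v_j>0\}|\leq\Big(\frac{\Lambda}{\Lambda-1}\Big)^n(\Lambda_{\Omega_j}-1)^n|\Omega_j|\longrightarrow0\,.
$$
Let $v\geq0$ be Lipschitz with compact support. For large $j$ it is a competitor in $\Omega_j$, and therefore
$$
\En_\Lambda(v)\geq\En_\Lambda(v_j)\geq\int_{\{v_j>0\}}\big(\lambda_0v_j^2-4nv_j\big)\geq-\frac{4n^2}{\lambda_0}\,|\{v_j>0\}|\longrightarrow0\,.
$$
Letting $\Lambda\downarrow1$ gives $\En_1(v)\geq0$, which is \eqref{SV}.

Now let $\psi\geq0$ be Lipschitz with compact support. For $s>0$ we apply \eqref{SV} to $v=\frac1n\big(\log(\psi/s)\big)_+$ and obtain
$$
\int_{\{\psi>s\}}\Big(\frac{|\nabla\psi|^2}{n^2\psi^2}+1-4\log\frac\psi s\Big)\geq0\,.
$$
We multiply by $2s$ and integrate over $s\in(0,\infty)$. Since $\int_0^\psi2s\,ds=\psi^2$ and $\int_0^\psi2s\log(\psi/s)\,ds=\psi^2/2$, the result is
\begin{equation}\label{poinc}
\int_M|\nabla\psi|^2\geq n^2\int_M\psi^2\,.
\end{equation}
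Hence $\lambda_0(M)\geq n^2$. \qed

\subsection{Proof of Theorems \ref{t2} and \ref{t1}}
An asymptotically Einstein metric is complete, because the function $b$ of Lemma \ref{l-b} is proper and has bounded gradient. We distinguish two cases.

\smallskip
\noindent{\bf Case 1 ($Y(\partial M)\geq0$).} Choose $\theta$ with $R_\theta\geq0$. By Lemmas \ref{l-b} and \ref{l-barrier}, we have $0<\lambda_0(M)\leq n^2$, and the sets $\Omega_c=\{b<c\}$ satisfy
$$
|\Omega_c|\,(\Lambda_{\Omega_c}-1)^n\leq Ce^{2nc}e^{-n\gamma c}\longrightarrow0\quad\text{as }c\to\infty\,,
$$
because $\gamma>2$. Theorem \ref{t3} gives \eqref{SV} and $\lambda_0(M)=n^2$.

\smallskip
\noindent{\bf Case 2 ($Y(\partial M)<0$).} Choose $\theta$ with $R_\theta<0$, and put $\Phi(c)=\En_1\big((c-b)_+\big)$. For large $c$,
$$
\Phi'(c)=\int_{\{b=c\}}\Big(|\nabla b|+\frac1{|\nabla b|}\Big)-4n|\Omega_c|\,.
$$
Integrating the first formula in \eqref{bexp} over $\Omega_c$ and using $\gamma<2n$, we get
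$$
2n|\Omega_c|=\int_{\{b=c\}}|\nabla b|+O\big(e^{(2n-\gamma)c}\big)\,.
$$
The second formula in \eqref{bexp} then shows that, for some $\kappa>0$ and all large $c$,
$$
\Phi'(c)=\int_{\{b=c\}}\frac{1-|\nabla b|^2}{|\nabla b|}+O\big(e^{(2n-\gamma)c}\big)\leq-\kappa\,e^{(2n-2)c}\,.
$$
So $\Phi(c)\to-\infty$, and \eqref{SV} fails.

\smallskip
This proves Theorem \ref{t2}. Theorem \ref{t1} follows from it and Theorem \ref{t-CY}. \qed

\subsection{Proof of Corollary \ref{cor}}
Here $\Lambda_\Omega=1$. By Proposition \ref{p-mono}, the only minimizer of $\En_\Lambda$ is zero for almost every $\Lambda>1$. Letting $\Lambda\downarrow1$, we see that \eqref{SV} holds for functions supported in $\Omega$. The derivation of \eqref{poinc} applies without change. \qed

\end{document}
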